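\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\f}{\mathbf f}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Three-dimensional solitary water waves carrying vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every positive integer $n$ and every speed below the least phase speed of linear waves, we construct fully localized solitary capillary-gravity waves on three-dimensional water of finite depth that carry $n$ submerged vortex rings. The waves have finite energy and a bounded, piecewise analytic velocity. Their vorticity is a sheet on $n$ analytic tori. In infinite depth we show that waves with compactly supported vorticity cannot be arbitrarily small at a fixed subcritical speed, and we construct waves carrying a ring at all speeds slightly below the critical one. These appear to be the first three-dimensional traveling water waves with nonzero, compactly supported vorticity. The proof is a gluing construction. It uses rings whose inner and outer streamlines cross, which makes the free boundary problem elliptic without axial symmetry.
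\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A wave of permanent form on a three-dimensional body of water is a solution of the free boundary incompressible Euler equations that is steady in a frame moving with velocity $ce_1$, $c>0$. Write $x=(x',x_3)$ with $x'\in\R^2$. The water occupies
\[
\Omega=\{-1<x_3<1+\eta(x')\}\quad\text{(finite depth)}\qquad\text{or}\qquad
\Omega=\{x_3<1+\eta(x')\}\quad\text{(infinite depth)},
\]
and $S$ denotes its upper boundary. If $v$ is the fluid velocity and $P$ the pressure, the relative velocity $u=v-ce_1$ satisfies
\begin{equation}\label{euler}
\begin{cases}
\dv(u\otimes u)+\nabla(P+gx_3)=0,\quad \dv u=0&\text{in }\mathcal D'(\Omega),\\
u\cdot N=0&\text{on }\p\Omega,\\
P=\sigma\mathcal K,\quad \mathcal K=-\dv\bigl(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\bigr)&\text{on }S.
\end{cases}
\end{equation}
Here $N$ is the unit normal, $g>0$ is the acceleration of gravity and $\sigma>0$ is the surface tension.

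By a \emph{solitary wave with compactly supported vorticity} we mean a solution with
\[
\eta\in C^2\cap W^{1,\infty}\cap H^2(\R^2),\qquad v\in L^2(\Omega),\qquad P\in L^1_{\rm loc}(\Omega),
\]
such that, outside a compact subset of $\Omega$, the pair $(v,P)$ is $C^1$ up to $\p\Omega$ and $\curl v=0$. Such a wave decays in every horizontal direction and has finite energy
\[
\frac12\int_\Omega|v|^2\,dx+\frac g2\int_{\R^2}\eta^2\,dx'+\sigma\int_{\R^2}\bigl(\sqrt{1+|\nabla\eta|^2}-1\bigr)dx'.
\]

In two dimensions there is by now a large theory of waves with localized vorticity. Shatah, Walsh and Zeng \cite{SWZ} constructed deep-water waves carrying a point vortex or a vortex patch, and Varholm \cite{V} treated vertical arrays of point vortices in finite depth. Chen, Varholm, Walsh and Wheeler \cite{CVWW} obtained large gravity waves carrying a point vortex or a hollow vortex. See \cite{DZ,SlWZ} for recent work. Ehrnstr\"om, Walsh and Zeng \cite{EWZ} found smooth stationary waves with a vortex spike, held in place by the opposing effects of the bed and the surface. Fan, Wang and Zheng \cite{FWZ}, whose paper is our starting point, extended this to a column of $n$ spikes near the heights $(n-2j+1)/n$.

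All these constructions use the planar structure of the vorticity equation, and much less is known in three dimensions. Fully localized \emph{irrotational} waves exist in the presence of surface tension \cite{GS,BGW18,BGW22} and do not exist without it \cite{LN}. The known rotational traveling waves are doubly periodic, with vorticity throughout the fluid \cite{LSW,SVW}. Chen, Walsh and Wheeler \cite{CWW} determined the far field that a three-dimensional deep-water solitary wave with localized vorticity must have, and pointed out that no existence result was available. The most basic question is whether a vortex ring can travel steadily beneath a free surface.

The obstacle is that a horizontal boundary destroys the axial symmetry of a ring that moves horizontally. Without symmetry the steady Euler equations have real characteristics, and perturbation of a toroidal flow is obstructed by resonances. This is the difficulty behind Grad's conjecture. Non-symmetric toroidal equilibria are known \cite{BL,ELP,GLT}, but those constructions do not match the toroidal region to a prescribed ambient flow.

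We answer the question with rings bounded by vortex sheets. Let $c_*$ be the least phase speed of linear waves:
\[
c_*^2=\inf_{t>0}\frac{(g+\sigma t^2)\tanh 2t}{t}\quad\text{in finite depth},\qquad c_*^2=2\sqrt{g\sigma}\quad\text{in infinite depth}.
\]

\begin{theorem}\label{main}
There are a torus of revolution $\Sigma_*$ about the $x_1$-axis and a constant $p<0$ with the following property. Let the depth be finite, $g,\sigma>0$, $0<c<c_*$ and $n\ge1$. For every sufficiently small $\delta>0$ there is a solitary wave of speed $c$ with compactly supported vorticity such that:
\begin{enumerate}
\item[(i)] The vorticity is a vortex sheet of nowhere vanishing strength on $n$ disjoint embedded tori $\Sigma_1,\dots,\Sigma_n\subset\Omega$. These tori and $S$ are real analytic, and $P$ is continuous. The velocity is bounded, and it is analytic up to the boundary in each component of $\Omega\setminus\bigcup_j\Sigma_j$.
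\item[(ii)] The surface $\delta^{-1}(\Sigma_j-\tau_je_3)$ is a normal graph over $\Sigma_*$ with $C^2$ norm $O(\delta^3)$. The heights satisfy $\tau=\tau^*+O(\delta)$, where $\tau^*$ is the unique critical point of the strictly convex function $W$ in \eqref{W}. Moreover $\tau_j^*\to(n-2j+1)/n$ as $c\to0$.
\item[(iii)] The profile $\eta$ is even in $x_1$ and $x_2$, and $\eta=\delta^3\eta_*+O(\delta^4)$ in $H^4(\R^2)$, where
\begin{equation}\label{etastar}
\widehat\eta_*(k)=-\frac{p\,c^2k_1^2\sum_j\cosh\bigl(|k|(1+\tau_j^*)\bigr)}{(g+\sigma|k|^2)|k|\sinh2|k|-c^2k_1^2\cosh2|k|}.
\end{equation}
\end{enumerate}
\end{theorem}

The theorem covers every positive surface tension and the whole subcritical range of speeds. The velocity near the rings is of order one, the rings have nonzero circulation, and the surface is not flat because $\eta_*\ne0$.

The bed is essential for such small waves. In deep water the two-dimensional waves of \cite{SWZ} have no small three-dimensional counterpart, whatever the structure of the vorticity. Rings can nevertheless be carried by waves near the critical speed.

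\begin{theorem}\label{deep}
Let the depth be infinite and $g,\sigma>0$.
\begin{enumerate}
\item[(a)] Every solitary wave with compactly supported vorticity and $\eta\not\equiv0$ satisfies
\begin{equation}\label{lower}
\frac{\sigma}{\sqrt{1+\|\nabla\eta\|_\infty^2}}\le\frac{c^4}{4g}+2c^2\|\eta\|_\infty .
\end{equation}
In particular, for each $c_1<c_*$ the norm $\|\eta\|_{W^{1,\infty}}$ is bounded away from zero among such waves with $c\le c_1$.
\item[(b)] There is $c_0<c_*$ such that, for every $c\in(c_0,c_*)$ and every sufficiently small $\delta>0$, there is a solitary wave of speed $c$ with $\eta\not\equiv0$ that has property {\rm(i)} of Theorem~\ref{main} with one torus, of diameter comparable to $\delta$.
\end{enumerate}
\end{theorem}

To our knowledge these are the first three-dimensional water waves with $c\neq0$ and nonzero, compactly supported vorticity. As for point vortices and hollow vortices in the plane, the vorticity is a measure. The waves are, however, distributional solutions of \eqref{euler} for a single homogeneous fluid, with no tension on the sheets. We do not obtain bounded vorticity, which is the three-dimensional class studied in \cite{CWW}, and we make no claim about stability.

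\subsection*{Outline of the construction}
Outside each ring the fluid circulates around the core, and inside it flows along the core. The two boundary velocities $u_+$ and $u_-$ are therefore not parallel. The linearized pressure balance has principal symbol
\begin{equation}\label{symbol}
\frac{(u_+\cdot k)^2+(u_-\cdot k)^2}{|k|},
\end{equation}
so it is elliptic and there are no small divisors. This is a steady form of a mechanism well known in magnetohydrodynamics, where non-collinear magnetic fields stabilize a current-vortex sheet (the Syrovatskii condition, see \cite{SuWZ}).

Section~\ref{s2} constructs a thin axisymmetric ring of this kind. As in the work of Meyer and Seis \cite{MS} on rings without swirl, we perturb a planar circular vortex. The main step is in Section~\ref{s3}: for strong swirl, the only non-axisymmetric element of the kernel in our symmetry class is the vertical translation. Section~\ref{s4} joins small copies of the ring to the free surface by an inner--outer scheme, as in \cite{FWZ}. Section~\ref{s5} chooses the heights so that the vertical force on each ring vanishes. In finite depth this is a balance between bed and surface, as in \cite{EWZ}. In infinite depth we place the ring under an irrotational wave of the type found in \cite{BGW22}.

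\medskip\noindent\textbf{Notation.}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the small parameter under discussion. We fix $\alpha\in(0,1/2)$ and a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The horizontal Fourier transform is $\hat f(k)=\int fe^{-ik\cdot x'}dx'$, and $\langle k\rangle=(1+|k|^2)^{1/2}$. We put $G_0=1/(4\pi|x|)$. A vector field is \emph{harmonic} if it is divergence free and curl free. A function of $x$ or $x'$ is \emph{even} if it is even in $x_1$ and $x_2$, and \emph{odd} if it is odd in $x_1$ and even in $x_2$. The tensor
\[
T(u)=\tfrac12|u|^2I-u\otimes u
\]
satisfies $\dv T(\nabla f)=-\Delta f\,\nabla f$. In particular it is divergence free when $u$ is harmonic.

\section{Reformulation of the free boundary problem}\label{s2}

Dividing velocities by $c$ and $(g,\sigma)$ by $c^2$, we assume $c=1$, except in Section~\ref{s52}. In finite depth the hypothesis on the speed becomes
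\begin{equation}\label{sub}
\mu(k):=\frac{k_1^2}{g+\sigma|k|^2}\le\nu|k|\tanh2|k|,\qquad \nu:=\frac{c^2}{c_*^2}<1 .
\end{equation}

\subsection{Piecewise harmonic flows}
On the boundary $\Sigma$ of a solid torus, $N$ is the outward normal, and the subscripts $+$ and $-$ refer to the outside and the inside.

\begin{lemma}\label{reform}
Let $D_1,\dots,D_n$ be solid tori with disjoint closures in $\Omega$, and let $S$ and $\Sigma_j=\p D_j$ be of class $C^{2,\alpha}$. Suppose that, in each component of $\Omega\setminus\bigcup_j\Sigma_j$, the field $u$ is harmonic, $C^{1,\alpha}$ up to the boundary and tangent to it. Suppose also that, for some constants $b_j$,
\begin{equation}\label{fbp}
\tfrac12\bigl(|u_+|^2-|u_-|^2\bigr)=b_j\ \text{ on }\Sigma_j,\qquad
\tfrac12|u|^2+g\eta+\sigma\mathcal K=\tfrac12\ \text{ on }S.
\end{equation}
Then \eqref{euler} holds with a continuous pressure, $S$ is analytic, and $u$ is analytic up to $\p\Omega$. If $u_+\times u_-\ne0$ on $\Sigma_j$, then $\Sigma_j$ is analytic and $u_\pm$ are analytic up to $\Sigma_j$. The last assertion is local.
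\end{lemma}

\begin{proof}
Put $P=\frac12-\frac12|u|^2-g(x_3-1)-\sum_jb_j1_{D_j}$. The Euler equations hold in each component. Since $P$ is continuous and $u_\pm\cdot N=0$, no surface terms arise in \eqref{euler}.

For regularity we use Morrey's theorem \cite[Section 6.8]{M}: a $C^{2,\alpha}$ solution of an analytic second order elliptic system in a half ball, with analytic boundary conditions of order at most two that satisfy the complementing condition, is analytic up to the flat boundary.

Near a point of $\Sigma_j$, choose coordinates in which $\Sigma_j=\{x_3=f(x')\}$ and $\nabla f(0)=0$. Extend $f$ harmonically to an upper half ball, and subtract a multiple of $x_3$ so that $\p_3f(0)=0$. Pull back local potentials of $u_\pm$ by $x\mapsto(x',f\pm x_3)$ to functions $\varphi_\pm$. Then $(\varphi_+,\varphi_-,f)$ solves an analytic system. Since $\p_3\varphi_\pm(0)=0$, the principal part of its linearization at the origin consists of three Laplace equations with boundary conditions
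\[
\pm\p_3\dot\varphi_\pm=u_\pm\cdot\nabla'\dot f,\qquad u_+\cdot\nabla'\dot\varphi_+=u_-\cdot\nabla'\dot\varphi_- .
\]
For a solution proportional to $e^{ik\cdot x'-|k|x_3}$, these say that \eqref{symbol} times $\dot f$ vanishes. Hence $\dot f=\dot\varphi_\pm=0$, which is the complementing condition. On $S$ there is one potential, and the conditions $\Delta'\dot f=0$, $-\p_3\dot\varphi=u\cdot\nabla'\dot f$ are again complementing. At the bed we use reflection.
\end{proof}

We next linearize the first condition in \eqref{fbp}. Let $\Sigma=\p D$ be a smooth torus, and for small $\xi\in C^{2,\alpha}(\Sigma)$ let $\Sigma_\xi=\{x+\xi N:x\in\Sigma\}$. On each side fix a harmonic field that extends across $\Sigma$ and has zero flux through it. Let $u_\pm$ be that field plus $\nabla\varphi_\pm$, where $\varphi_\pm$ solves the Neumann problem that makes $u_\pm$ tangent to $\Sigma_\xi$, and $\varphi_+\to0$ at infinity in $\R^3$.

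\begin{lemma}\label{shape}
The map $\xi\mapsto\frac12(|u_+|^2-|u_-|^2)\circ({\rm id}+\xi N)$ is smooth from a neighborhood of $0$ in $C^{2,\alpha}(\Sigma)$ to $C^{1,\alpha}(\Sigma)$. Its derivative at $0$ is
\begin{equation}\label{L}
L\xi=u_+\cdot\nabla\dot\varphi_+-u_-\cdot\nabla\dot\varphi_--V\xi,\qquad V=-\tfrac12\p_N\bigl(|u_+|^2-|u_-|^2\bigr),
\end{equation}
where $\dot\varphi_\pm$ are harmonic, $\dot\varphi_+$ decays, and $\p_N\dot\varphi_\pm=\dv_\Sigma(\xi u_\pm)$. The operator $L$ is a symmetric pseudodifferential operator with principal symbol \eqref{symbol}, and
\begin{equation}\label{form}
\int_\Sigma\xi L\xi=\int_{\R^3\setminus D}|\nabla\dot\varphi_+|^2+\int_D|\nabla\dot\varphi_-|^2-\int_\Sigma V\xi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Pull back by a $C^{2,\alpha}$ diffeomorphism that depends affinely on $\xi$ and is the identity away from $\Sigma$. The coefficients and data of the Neumann problems depend smoothly on $\xi$ in $C^{1,\alpha}$, so Schauder theory gives smoothness. For a test function $\zeta$, the integral of $u_-\cdot\nabla\zeta$ over the inside of $\Sigma_\xi$ vanishes. Differentiation gives $\int_D\nabla\dot\varphi_-\cdot\nabla\zeta+\int_\Sigma\xi u_-\cdot\nabla\zeta=0$, which is the stated Neumann condition. The outside is treated in the same way. Now \eqref{L} is the chain rule, and symmetry and \eqref{form} follow by integration by parts. Finally, the maps $\p_N\dot\varphi_\pm\mapsto\dot\varphi_\pm|_\Sigma$ are pseudodifferential with principal symbols $\mp|k|^{-1}$ \cite[Chapter 7]{T}.
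\end{proof}

\subsection{Approximate solution}\label{s22}
The building block is a ring in $\R^3$ with radius $1/a$ and core radius close to $1$, where $a>0$ is small. Write $x_2=r\sin\vartheta$, $x_3=r\cos\vartheta$, and
\[
y=(r-1/a,\;x_1)=|y|(\cos\theta,\sin\theta),\qquad w=ar=1+ay_1 .
\]
For a small function $\rho(\theta)=\rho(-\theta)$ let $\omega^-=\{|y|<1+\rho(\theta)\}$, and let $\omega^+$ be its exterior in the half plane $\{w>0\}$. Rotating $\p\omega^-$ about the $x_1$-axis gives a torus $\Sigma$. The diffeomorphism
\[
\Theta(y)=y+\chi\bigl(4\bigl||y|-1\bigr|\bigr)\rho(\theta)\,y/|y|
\]
maps the unit disc onto $\omega^-$.

Let $A$ be the Biot--Savart field of the circle $y=0$ with circulation $2\pi$. With $y^\perp=(-y_2,y_1)$, its meridional components are given by the classical formula
\[
A=-w^{-1}\nabla^\perp\bigl(\sqrt w\,\Upsilon(a^2|y|^2/w)\bigr),\qquad
\Upsilon(s)=\int_0^\pi\frac{\cos t\,dt}{\sqrt{2-2\cos t+s}} .
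\]
The elliptic integral has the form $\Upsilon_1(s)\log s+\Upsilon_2(s)$, with $\Upsilon_1,\Upsilon_2$ analytic near $0$ and $\Upsilon_1(0)=-\frac12$. Hence, in every $C^l$ norm on $\frac12\le|y|\le4$,
\begin{equation}\label{A}
A=y^\perp/|y|^2+O(a|\log a|).
\end{equation}
We take
\begin{equation}\label{ring}
u_+=A-Ue_1+\nabla\varphi,\qquad u_-=a^{-1/4}w^{-1}e_\vartheta ,
\end{equation}
where $\varphi$ is the decaying harmonic function that makes $u_+$ tangent to $\Sigma$. The field $u_-$ is harmonic and already tangent.

\begin{prop}\label{exist}
For all small $a$ there are $\rho$ and $U$, with $\|\rho\|_{C^{2,\alpha}}+|U-\frac12\sqrt a|\lesssim a|\log a|$, such that $|u_+|^2-|u_-|^2$ is constant on $\Sigma$. The torus $\Sigma$ is analytic, and $u_+=y^\perp/|y|^2+O(\sqrt a)$ in $C^1(\overline{\omega^+}\cap\{|y|\le3\})$. For large $|x|$ we have $A+\nabla\varphi=\nabla\psi$, where $\psi=p_a\p_1G_0+O(|x|^{-3})$ and $p_a<0$.
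\end{prop}

\begin{proof}
First let $\rho=0$. Given $f(\theta)$ of mean zero and $\mathbf g$ supported in $|y|\le2$, consider the problem
\[
\int_{\omega^+}w\nabla\varphi\cdot\nabla\zeta\,dy=\int_{\omega^+}\mathbf g\cdot\nabla\zeta\,dy-\int_{|y|=1}f\zeta\,d\theta\qquad\text{for all $\zeta$ of finite energy}.
\]
The trace and Poincar\'e inequalities on a fixed annulus, the Lax--Milgram lemma and Schauder estimates give, uniformly in $a$,
\begin{equation}\label{neu}
\|\sqrt w\,\nabla\varphi\|_{L^2}+\|\nabla\varphi\|_{C^{1,\alpha}(1\le|y|\le3)}\lesssim\|f\|_{C^{1,\alpha}}+\|\mathbf g\|_{C^{1,\alpha}},
\end{equation}
and likewise in higher H\"older norms.

Let $\mathbf g=0$ and $\|f\|_{C^{1,\alpha}}=1$. Let $\varphi^0$ be the decaying solution of the planar problem, in which $w=1$, and write $\nabla\varphi^0=\nabla^\perp\psi^0$. Both $\varphi^0$ and $\psi^0$ are $O(|y|^{-1})$, with gradients $O(|y|^{-2})$. With $\chi_a=\chi(4a|y|)$ we have
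\[
\int w\nabla(\varphi-\chi_a\varphi^0)\cdot\nabla\zeta=\int\bigl(\nabla^\perp(\chi_a\psi^0)-w\nabla(\chi_a\varphi^0)\bigr)\cdot\nabla\zeta .
\]
The field on the right is $O(a/|y|)$ and is supported in $|y|\le1/(2a)$. The energy and Schauder estimates therefore give
\begin{equation}\label{planar}
\|\nabla(\varphi-\varphi^0)\|_{C^{1,\alpha}(1\le|y|\le3)}\lesssim a|\log a| .
\end{equation}

Now define a function of $\theta$ by
\[
\mathcal F(\rho,U,b)=\Bigl[\tfrac12(|u_+|^2-1)-\tfrac12a^{-1/2}(w^{-2}-1)-b\Bigr]_{\p\omega^-}.
\]
Pulling back by $\Theta$ changes the coefficients only in $|y|\le2$. By \eqref{neu} and a Neumann series, $\mathcal F$ is smooth on a fixed ball of $C^{2,\alpha}\times\R^2$, with values in $C^{1,\alpha}$ and second derivative bounded uniformly in $a$. By \eqref{A}, \eqref{neu}, \eqref{planar} and Lemma~\ref{shape},
\[
\mathcal F(0)=\sqrt a\cos\theta+O(a|\log a|),
\]
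and $D\mathcal F(0)$ differs by $O(\sqrt a)$ in norm from the planar operator
\[
(\rho,U,b)\longmapsto(|\p_\theta|-1)\rho-2U\cos\theta-b .
\]
Indeed, in the plane the Neumann datum $\p_\theta\rho$ produces the tangential velocity $|\p_\theta|\rho$, we have $V=1$, and the uniform stream past the disc has tangential velocity $-2U\cos\theta$.

Restrict $\rho$ to the modes $\cos j\theta$ with $j\ge2$. The planar operator is then an isomorphism onto the cosine series in $C^{1,\alpha}$. The contraction principle gives a zero of $\mathcal F$ at $(0,\frac12\sqrt a,0)+O(a|\log a|)$, and
\begin{equation}\label{axi}
D\mathcal F\text{ is an isomorphism at this zero.}
\end{equation}
The estimate for $u_+$ follows from \eqref{neu}. Since $u_+$ and $u_-$ are nonzero and orthogonal, $\Sigma$ is analytic by Lemma~\ref{reform}.

The exterior of a large ball is simply connected, so there $A+\nabla\varphi$ has a decaying potential $\psi$, which is odd. The circular filament contributes $-2\pi\cdot\pi a^{-2}$ to $p_a$. By Green's formula the contribution of $\varphi$ is at most $\int_\Sigma(|\varphi|+|x_1\p_N\varphi|)\lesssim a^{-1}$. Hence $p_a<0$.
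\end{proof}

\subsection{Boundary correction}
Let the depth be finite and $\Omega_0=\R^2\times(-1,1)$. For $v=\nabla\Phi$, the linearized boundary conditions are
\begin{equation}\label{linbc}
\p_3\Phi=0\ \text{ at }x_3=-1,\qquad \p_3\Phi=-\p_1\eta,\quad(g-\sigma\Delta)\eta=\p_1\Phi\ \text{ at }x_3=1 .
\end{equation}
Thus $\p_3\hat\Phi=\mu\hat\Phi$ at the top. Put $t=|k|$ and $\varrho=(t+\mu)/(t-\mu)$. Solving an ordinary differential equation in $z=x_3$, we find that the Green function of $-\Delta$ with these conditions and pole $z'e_3$ has transform
\[
\hat G(k;z,z')=\frac{e^{-t|z-z'|}}{2t}+\hat H,\qquad
\hat H=\frac{e^{-t(2+z+z')}+\varrho\bigl(e^{-t(2-z-z')}+e^{-t(4+z-z')}+e^{-t(4-z+z')}\bigr)}{2t(1-\varrho e^{-4t})}.
\]
In particular
\begin{equation}\label{Gtop}
\hat G(k;1,z')=\frac{\cosh t(1+z')}{t\sinh2t-\mu\cosh2t}.
\end{equation}
By \eqref{sub}, we have $1\le\varrho\le\frac{1+\nu}{1-\nu}$ and $1-\varrho e^{-4t}\ge(1-\nu)\tanh2t$. Hence $\hat H>0$ and $t^2\hat H$ is bounded near $k=0$. We only use $\p_1G$, which is therefore well defined and has square integrable gradient away from the pole.

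On the simplex $1>\tau_1>\dots>\tau_n>-1$ define
\begin{equation}\label{W}
W(\tau)=\frac12\sum_{i,j}K(\tau_i,\tau_j)+\sum_{i<j}\frac1{4\pi(\tau_i-\tau_j)^3},\qquad
K(z,z')=\frac1{4\pi^2}\int_{\R^2}k_1^2\hat H\,dk .
\end{equation}

\begin{lemma}\label{convex}
The function $W$ has positive definite Hessian and exactly one critical point $\tau^*$. As $\nu\to0$, $\tau_j^*\to(n-2j+1)/n$.
\end{lemma}

\begin{proof}
We have $(4\pi^2)^{-1}\int k_1^2e^{-ts}(2t)^{-1}dk=1/(4\pi s^3)$ for $s>0$. Thus $W$ is a positive superposition of exponentials of linear functions of $\tau$. These include $e^{\pm2t\tau_j}$ for every $j$, so the Hessian is positive definite. Also $4\pi K(z,z)\ge(2+2z)^{-3}+(2-2z)^{-3}$, so $W\to\infty$ at the boundary of the simplex. This gives $\tau^*$.

As $\nu\to0$, $W$ converges locally uniformly to the function obtained by setting $\varrho=1$. For that function, $4\pi K(z,z')$ is the sum of $|z-z''|^{-3}$ over the iterated reflections $z''$ of $z'$ in $\pm1$. The points $(n-2j+1)/n$ and their reflections form an arithmetic progression, so by symmetry they are its critical point. Strict convexity gives convergence of the minimizers.
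\end{proof}

\section{Linear theory}\label{s3}

\subsection{The inner--outer gluing system}\label{s31}
Fix $a$ so small that Propositions~\ref{exist} and \ref{kernel} hold. Divide the velocity \eqref{ring} by $U>0$, and rescale lengths so that the ring lies in the open ball $B_{1/2}$. We call the resulting torus $\Sigma_*$ and its dipole coefficient $p<0$. We keep the letter $A$ for the Biot--Savart field of its core circle.

Let $\mathcal H$ be the space of bounded odd harmonic functions on $B_2$, with the supremum norm. For $h\in\mathcal H$, small even $\xi\in C^{2,\alpha}(\Sigma_*)$ and $\gamma=(\Gamma,\kappa,b)\in\R^3$, put
\[
u_+=-e_1+\nabla h+\Gamma A+\nabla\varphi_+,\qquad u_-=\kappa r^{-1}e_\vartheta+\nabla\varphi_- ,
\]
with $\varphi_\pm$ as in Lemma~\ref{shape}. By reflection symmetry, the function
\[
\mathcal J(\xi,\gamma,h)=\tfrac12\bigl(|u_+|^2-|u_-|^2\bigr)\circ({\rm id}+\xi N)-b
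\]
is even. It vanishes at the point $(0,\gamma_*,0)$ that represents the ring. The \emph{inner problem} is to find $(\xi,\gamma,\lambda)$, for given $h$, such that
\begin{equation}\label{inner}
\mathcal J(\xi,\gamma,h)=\lambda N_3\quad\text{on }\Sigma_* .
\end{equation}
For $|x|\ge\frac12$ we have $\Gamma A+\nabla\varphi_+=\nabla\psi$, where $\psi$ is odd, harmonic and decaying.

Let $\tau$ range over a small closed ball about $\tau^*$, and put $X_j=\tau_je_3$. Fix $d>0$ so that the balls $B_{3d}(X_j)$ are always disjoint and contained in $\Omega_0$, and let $2\delta<d$. Given solutions of \eqref{inner} with data $h_j$ and far fields $\psi_j$, put
\begin{equation}\label{F}
\Psi_j=\delta\psi_j\Bigl(\frac{x-X_j}\delta\Bigr),\quad\chi_j=\chi\Bigl(\frac{|x-X_j|}d\Bigr),\quad
F=-\sum_j\bigl(2\nabla\chi_j\cdot\nabla\Psi_j+\Psi_j\Delta\chi_j\bigr).
\end{equation}
The \emph{outer problem} is to find an odd $\Phi$ and an even $\eta$ such that
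\begin{equation}\label{outer}
\begin{cases}
\Delta\Phi=F&\text{in }\Omega,\\
(\nabla\Phi-e_1)\cdot N=0&\text{on }\p\Omega,\\
g\eta+\sigma\mathcal K-\p_1\Phi+\frac12|\nabla\Phi|^2=0&\text{on }S.
\end{cases}
\end{equation}
The two problems are coupled by
\begin{equation}\label{match}
h_j(x)=\delta^{-1}\Phi(X_j+\delta x).
\end{equation}
Suppose that \eqref{inner}--\eqref{match} hold. Define $u=-e_1+\nabla(\Phi+\sum_j\chi_j\Psi_j)$ outside the balls $B_\delta(X_j)$. In $B_{2\delta}(X_j)$ let $u$ be the $j$th inner field evaluated at $(x-X_j)/\delta$. By \eqref{match} the two definitions agree on the overlap. If all the multipliers $\lambda_j$ vanish, then Lemma~\ref{reform} applies and we have a water wave.

\subsection{Linear theory for the inner problem}
Let $L$ be the operator \eqref{L} for the ring of Proposition~\ref{exist}. Translates of the ring are solutions with the same circulations, so $LN_3=0$.

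\begin{prop}\label{kernel}
For small $a$, every even function in the kernel of $L$ with zero mean in $\vartheta$ is a multiple of $N_3$.
\end{prop}

We use the variables of Section~\ref{s22}. The operator $L$ is elliptic and commutes with rotations about the $x_1$-axis. It therefore suffices to consider smooth functions $\xi(\theta)\cos m\vartheta$ with $m\ge1$ and $\xi(-\theta)=\xi(\theta)$. Below, $o(1)$ refers to $a\to0$, and all estimates are uniform in $m$ and $\xi$.

Let $y(\theta)$ parametrize $\p\omega^-$, let $q=|u_+|$ on this curve, and put
\[
f=wq\xi,\qquad\vk=ma,\qquad\beta=\frac{|y'|}{w^2q},\qquad\tilde V=\frac{V|y'|}{wq^2}.
\]
By Proposition~\ref{exist}, $\beta=1+o(1)$ in $C^1$ and $\tilde V=1+o(1)$ uniformly. The outer and inner Neumann data in Lemma~\ref{shape} are
\[
\frac{f'}{w|y'|}\cos m\vartheta\qquad\text{and}\qquad-\frac{a^{-1/4}\vk\beta f}{w|y'|}\sin m\vartheta .
\]
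Hence \eqref{form} equals $(\pi/a)Q_\vk(f)$, where
\begin{align*}
Q_\vk(f)&=E_\vk(f)+I_\vk(f)-\int\tilde Vf^2d\theta,&
\mathcal D^\pm_\vk(\varphi)&=\int_{\omega^\pm}\Bigl(w|\nabla\varphi|^2+\frac{\vk^2\varphi^2}w\Bigr)dy,\\
E_\vk(f)&=\sup_\varphi\Bigl\{2\int f'\varphi\,d\theta-\mathcal D_\vk^+(\varphi)\Bigr\},&
I_\vk(f)&=\frac{\vk^2}{\sqrt a}\sup_\varphi\Bigl\{2\int\beta f\varphi\,d\theta-\mathcal D_\vk^-(\varphi)\Bigr\}.
\end{align*}
The outer energy $E_\vk$ decreases with $\vk$ and the inner energy $I_\vk$ increases. The swirl in \eqref{ring} was chosen so that the second effect dominates. For $f=\sum_jf_je^{ij\theta}$ write $[f]^2=2\pi\sum_j|j||f_j|^2$ and $\|f\|^2=[f]^2+\|f\|_{L^2}^2$.

\begin{lemma}\label{ext}
We have $(1-o(1))[f]^2\le E_0(f)\lesssim[f]^2$. For $\vk\ge a$,
\[
0\le E_0(f)-E_\vk(f)\lesssim\vk^2|\log a|\,[f]^2 .
\]
\end{lemma}

\begin{proof}
The upper bound for $E_0$ is the trace inequality. For the lower bound, take the decaying planar harmonic extension of $|\p_\theta|^{-1}f'$, multiply it by $\chi(\sqrt a|y|)$, and transport it by $\Theta$. This test function has $\int f'\varphi=[f]^2$ and $\mathcal D_0^+(\varphi)=(1+o(1))[f]^2$.

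Now let $\varphi$ be the maximizer for $E_0$, and let $J(t)=\int_{\omega^+\cap\{|y|>t\}}w|\nabla\varphi|^2$ for $2\le t\le1/(2a)$. The flux of $w\nabla\varphi$ through $|y|=t$ vanishes. Let $\varphi_t$ be the mean of $\varphi$ on this circle. Green's formula and Wirtinger's inequality give
\[
J(t)=-\int_{|y|=t}w(\varphi-\varphi_t)\p_{|y|}\varphi\le-\frac t2\,\frac{1+at}{1-at}\,J'(t).
\]
Thus $J'\le(-2/t+4a)J$, and so $J(t)\lesssim t^{-2}[f]^2$.

Let $\bar\varphi$ be the mean of $\varphi$ on $1/(4a)<|y|<1/(2a)$. By Poincar\'e's inequality, the means of $\varphi$ on two consecutive dyadic annuli of radius about $t$ differ by $O(t^{-1}[f])$. Summing inwards, the mean on such an annulus differs from $\bar\varphi$ by $O(t^{-1}[f])$. Hence the integral of $(\varphi-\bar\varphi)^2$ over each of these $O(|\log a|)$ annuli, and over the remaining region next to $\p\omega^-$, is $O([f]^2)$. Therefore $\zeta=\chi(4a|y|)(\varphi-\bar\varphi)$ satisfies
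\[
\int\zeta^2/w\lesssim|\log a|[f]^2,\qquad\mathcal D_0^+(\varphi-\zeta)\lesssim J\bigl(1/(4a)\bigr)\lesssim a^2[f]^2 .
\]
Using $\zeta$ as a test function gives $E_\vk\ge E_0-\mathcal D_0^+(\varphi-\zeta)-\vk^2\int\zeta^2/w$, which proves the lemma.
\end{proof}

Let $\bar y_1$ be the mean of $y_1$ over $\omega^-$ with weight $1/w$, and put
\[
\ell(f)=\int\beta f\,(y_1-\bar y_1)\,d\theta=\int f\cos\theta\,d\theta+o(1)\|f\|_{L^2}.
\]

\begin{lemma}\label{int}
We have $I_a(f)\gtrsim a^{-1/2}(\int\beta f\,d\theta)^2$. For $2a\le\vk\le1$,
\[
I_\vk(f)-I_a(f)\gtrsim a^{-1/2}\vk^2\ell(f)^2 .
\]
\end{lemma}

\begin{proof}
Let $0=\Lambda_0<\Lambda_1\le\cdots$ be the Neumann eigenvalues of $-w\dv(w\nabla\,\cdot\,)$ on $\omega^-$, with eigenfunctions $\phi_j$ orthonormal in $L^2(dy/w)$. Poincar\'e's inequality gives $\Lambda_1\gtrsim1$. With $s_j=\int\beta f\phi_j\,d\theta$,
\[
I_\vk(f)=a^{-1/2}\sum_{j\ge0}\frac{\vk^2}{\vk^2+\Lambda_j}s_j^2 .
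\]
The term $j=0$ is independent of $\vk$ and gives the first claim. For the second,
\[
\sqrt a\,(I_\vk-I_a)=\sum_{j\ge1}\frac{(\vk^2-a^2)\Lambda_js_j^2}{(\vk^2+\Lambda_j)(a^2+\Lambda_j)}\gtrsim\vk^2\sum_{j\ge1}\frac{s_j^2}{\Lambda_j}\ge\frac{\vk^2\ell(f)^2}{\int_{\omega^-}w}.
\]
The last step is the Cauchy--Schwarz inequality for the eigenfunction expansion of $y_1-\bar y_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{kernel}]
A kernel element has $Q_\vk(f)=0$. We distinguish three cases.

\emph{Case 1: $m=1$.} The function $N_3$ corresponds to some $f_*=\cos\theta+o(1)$ in $C^1$, so $\ell(f_*)=\pi+o(1)$. Write $f=tf_*+f^\circ$ with $\ell(f^\circ)=0$. Since $LN_3=0$, we have $Q_a(f)=Q_a(f^\circ)$. As $f^\circ$ is a cosine series, $f^\circ_{\pm1}=o(1)\|f^\circ\|$. The two lemmas give
\begin{equation}\label{Q1}
Q_a(f)\ge[f^\circ]^2+\Bigl(\int f^\circ\Bigr)^2-\|f^\circ\|_{L^2}^2-o(1)\|f^\circ\|^2\gtrsim\|f^\circ\|^2 .
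\end{equation}
Hence a kernel element is a multiple of $N_3$.

\emph{Case 2: $2a\le\vk\le a^{1/8}$.} With the same decomposition, \eqref{Q1} and the two lemmas give
\[
Q_\vk(f)\ge C^{-1}\|f^\circ\|^2+C^{-1}a^{-1/2}\vk^2t^2-C\vk^2|\log a|\bigl(t^2+\|f^\circ\|^2\bigr).
\]
For small $a$ this is positive unless $f=0$.

\emph{Case 3: $\vk\ge a^{1/8}$.} Put $n_j=1+|j|+\vk$. Extend a boundary function $\sum_j\zeta_je^{ij\theta}$ to either side of the unit circle by
\[
\chi\bigl(4\bigl||y|-1\bigr|\bigr)\sum_j\zeta_je^{ij\theta-n_j||y|-1|},
\]
and transport it by $\Theta$. The result $\varphi$ satisfies $\mathcal D_\vk^+(\varphi)+\mathcal D_\vk^-(\varphi/\beta)\lesssim\sum_jn_j|\zeta_j|^2$. Using these test functions and optimizing over the $\zeta_j$, we obtain
\[
E_\vk(f)+I_\vk(f)\gtrsim\sum_j\frac{j^2+a^{-1/2}\vk^2}{1+|j|+\vk}|f_j|^2 .
\]
The square root of the numerator is at least $\max\{a^{-1/8},|j|,\vk\}$. Each fraction is therefore at least $\frac13a^{-1/8}$. For small $a$ this dominates $\tilde V$, so $Q_\vk(f)>0$ unless $f=0$.
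\end{proof}

\begin{lemma}\label{onto}
The derivative of $(\xi,\gamma,\lambda)\mapsto\mathcal J(\xi,\gamma,0)-\lambda N_3$ at $(0,\gamma_*,0)$ maps onto the even functions in $C^{1,\alpha}(\Sigma_*)$ and has finite-dimensional kernel.
\end{lemma}

\begin{proof}
Since $L$ is symmetric and elliptic of order one, $L:C^{2,\alpha}\to C^{1,\alpha}$ is Fredholm and its range is the $L^2$-orthogonal complement of its kernel. It commutes with both reflections and with averaging in $\vartheta$. By Proposition~\ref{kernel}, every even function with zero mean in $\vartheta$ has the form $L\xi-\lambda N_3$ with $\xi$ even.

By \eqref{axi}, every even axisymmetric function is attained by varying the shape, $b$ and the speed $U$. Tangential reparametrizations contribute nothing, since $\mathcal J$ vanishes identically on the ring. Replacing $(U,\Gamma,\kappa,b)$ by $(tU,t\Gamma,t\kappa,t^2b)$ multiplies $\mathcal J$ by $t^2$. Hence at a zero the derivative in $U$ is a combination of the derivatives in $\gamma$, and $U$ may be kept fixed.
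\end{proof}

\subsection{Linear theory for the outer problem}
Let $\mathcal X$ be the space of pairs $(\Phi,\eta)$, with $\Phi$ odd and $\eta$ even, normed by $\|\nabla\Phi\|_{H^3(\Omega_0)}+\|\eta\|_{H^{9/2}(\R^2)}$.

\begin{lemma}\label{linout}
Let $\f\in H^3(\Omega_0;\R^3)$ have the parities of the gradient of an odd function, and let $R\in H^{5/2}(\R^2)$ be even. The problem
\begin{gather*}
\dv(\nabla\Phi-\f)=0\ \text{ in }\Omega_0,\qquad\p_3\Phi-\f_3=0\ \text{ at }x_3=-1,\\
\p_3\Phi-\f_3=-\p_1\eta,\qquad(g-\sigma\Delta)\eta-\p_1\Phi=R\ \text{ at }x_3=1
\end{gather*}
has a unique solution in $\mathcal X$, of norm at most $C(\|\f\|_{H^3}+\|R\|_{H^{5/2}})$.
\end{lemma}

\begin{proof}
Let $\nabla\Phi^1$ be the $L^2$ projection of $\f$ onto gradients. Local estimates for the Neumann problem, summed over unit cells, give $\|\nabla\Phi^1\|_{H^3}\lesssim\|\f\|_{H^3}$. The first three equations say that
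\[
\hat\Phi=\hat\Phi^1-ik_1\hat\eta\,\frac{\cosh t(1+x_3)}{t\sinh2t},\qquad t=|k|.
\]
The gradient of the second term is bounded in $H^3$ by $C\|\eta\|_{H^{9/2}}$. The fourth equation becomes
\[
\Bigl(g+\sigma t^2-\frac{k_1^2}{t\tanh2t}\Bigr)\hat\eta=\hat R+\widehat{\p_1\Phi^1}\big|_{x_3=1}.
\]
By \eqref{sub} the symbol is at least $(1-\nu)(g+\sigma t^2)$, and the trace theorem finishes the proof.
\end{proof}

\section{Solving the gluing system}\label{s4}

\subsection{Solving the outer problem}
Let $F\in C^3$ be odd and supported in $\bigcup_j\overline{B_{2d}(X_j)}$. Then
\begin{equation}\label{f0}
F=\p_1f_0,\qquad f_0=\int_{-\infty}^{x_1}F\,dx_1,
\end{equation}
and $f_0$ is supported in the same balls. We flatten $\Omega$ by
\[
Y(x)=x+\chi\bigl(2(1-x_3)/d\bigr)\bigl(e^{(x_3-1)\langle D\rangle}\eta\bigr)(x')\,e_3 .
\]
This map is the identity on those balls, and $\|Y-{\rm id}\|_{H^5(\Omega_0)}\lesssim\|\eta\|_{H^{9/2}}$. We write $\Phi$ also for $\Phi\circ Y$.

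\begin{prop}\label{solveout}
For small $F$, problem \eqref{outer} has a unique small solution in $\mathcal X$. It depends smoothly on $f_0\in H^3$, and it differs by $O(\|F\|_{C^3}^2)$ from the solution of $\Delta\Phi=F$ with the conditions \eqref{linbc}.
\end{prop}

\begin{proof}
Put $M=(\det DY)DY^{-1}DY^{-T}$ and $v=DY^{-T}\nabla\Phi$. Then \eqref{outer} is the problem of Lemma~\ref{linout} with
\[
\f=f_0e_1+(I-M)\nabla\Phi,\qquad R=\Bigl[v_1-\p_1\Phi-\tfrac12|v|^2\Bigr]_{x_3=1}-\sigma(\mathcal K+\Delta\eta).
\]
The spaces $H^3(\Omega_0)$, $H^{5/2}(\R^2)$ and $H^{7/2}(\R^2)$ are algebras. Hence $(I-M)\nabla\Phi$ and $R$ are smooth near the origin of $\mathcal X$ and vanish there to second order. The implicit function theorem applies.
\end{proof}

\subsection{Solving the inner problem}
The next proposition does not involve the depth. Formula \eqref{force} is a version of Lagally's classical formula for the force on a dipole.

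\begin{prop}\label{solvein}
There is $r_0>0$ such that \eqref{inner} has a solution $(\xi,\gamma,\lambda)$ for $\|h\|_{\mathcal H}\le r_0$, equal to $(0,\gamma_*,0)$ at $h=0$, with $u_+\times u_-\ne0$ on the torus. This solution and $\psi|_{\p B_1}\in C^0$ are Lipschitz in $h$. Moreover $\psi=p(h)\p_1G_0+O(|x|^{-3})$, where $p(h)=p+O(\|h\|_{\mathcal H})$ and $p(h)\le p/2$. Finally, $\lambda$ is a positive multiple of a continuous function $\Pi(h)$ that satisfies
\begin{equation}\label{force}
\Pi(h)=-p(h)\,\p_1\p_3h(0)+O\bigl(\|\nabla^3h\|_{L^\infty(B_1)}\bigr).
\end{equation}
\end{prop}

\begin{proof}
All derivatives of $h$ on $B_1$ are controlled by $\|h\|_{\mathcal H}$, so $\mathcal J$ is smooth as in Lemma~\ref{shape}. Apply the implicit function theorem on a closed complement of the kernel in Lemma~\ref{onto}. Together with the multipole expansion of the odd function $\psi$, this gives everything except the last sentence.

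Let $N^\xi$ be the normal of the perturbed torus $\Sigma_\xi$, and define
\[
\Pi=\int_{\Sigma_\xi}\Bigl(\tfrac12|u_+|^2-\tfrac12|u_-|^2-b\Bigr)N_3^\xi\,dS .
\]
By \eqref{inner}, $\Pi$ equals $\lambda$ times a number close to $\int_{\Sigma_*}N_3^2>0$. Since $T(u_\pm)N^\xi=\frac12|u_\pm|^2N^\xi$, the divergence theorem shows that the terms with $u_-$ and $b$ integrate to zero, and that $\Pi$ is the flux of $T(u_+)e_3$ through $\p B_1$.

Put $\tilde\psi=(1-\chi(2|x|))\psi$. On $\p B_1$ we have $u_+=\nabla(h-x_1+\tilde\psi)$, so
\[
\Pi=-\int_{B_1}(\p_3h+\p_3\tilde\psi)\Delta\tilde\psi=-\int_{B_1}\p_3h\,\Delta\tilde\psi .
\]
The omitted term is the flux of $T(\nabla\psi)e_3$ through an arbitrarily large sphere, and so it vanishes. By oddness, $\Delta\tilde\psi$ is orthogonal to $1$, $x_2$ and $x_3$. By Green's formula, $\int x_1\Delta\tilde\psi=p(h)$. Taylor expansion of $\p_3h$ gives \eqref{force}.
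\end{proof}

\begin{prop}\label{glue}
For small $\delta$, system \eqref{inner}--\eqref{match} has a solution that depends continuously on $\tau$. It satisfies $\|h_j\|_{\mathcal H}\lesssim\delta^3$ and
\begin{equation}\label{expand}
(\Phi,\eta)=\delta^3p\,(\Phi^\tau,\eta^\tau)+O(\delta^4)\quad\text{in }\mathcal X,
\end{equation}
where
\[
\Phi^\tau=\sum_j\bigl(\p_1G(\cdot\,,\tau_j)-\chi_j\p_1G_0(\cdot-X_j)\bigr),\qquad\eta^\tau=(g-\sigma\Delta)^{-1}\p_1\Phi^\tau|_{x_3=1}.
\]
\end{prop}

\begin{proof}
Given $h_1,\dots,h_n$ of norm at most $r_0$, solve the inner problems, form $F$ by \eqref{F}, solve the outer problem, and define new functions $h_j$ by \eqref{match}.

An odd decaying harmonic function has no monopole term. Thus the linear map $(\psi_j|_{\p B_1})_j\mapsto F$ has norm $O(\delta^3)$ from $C^0$ to every $C^l$. The function $\Phi$ is harmonic in $B_d(X_j)$ and vanishes at $X_j$. By interior estimates, the right side of \eqref{match} is bounded in $\mathcal H$ by $C\|\nabla\Phi\|_{L^2}$, and the same holds for differences. The composite map therefore has size and Lipschitz constant $O(\delta^3)$. It is continuous in $\tau$, so it has a unique fixed point, which is continuous in $\tau$.

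At the fixed point, $\Psi_j=\delta^3p\,\p_1G_0(\cdot-X_j)+O(\delta^4)$ with all derivatives on the support of $\nabla\chi_j$. The pair $\delta^3p(\Phi^\tau,\eta^\tau)$ solves the linear outer problem with the source produced by the leading terms. Proposition~\ref{solveout} gives \eqref{expand}.
\end{proof}

\section{Proof of the main results}\label{s5}

\subsection{Finite depth}
\begin{proof}[Proof of Theorem~\ref{main}]
For $z$ near $\tau_i$, the definition of $K$ gives
\[
-\p_1\Phi^\tau(ze_3)=\sum_jK(z,\tau_j)+\sum_{j\ne i}\frac1{4\pi|z-\tau_j|^3}.
\]
Since $K$ is symmetric, $-\p_1\p_3\Phi^\tau(X_i)=\p_{\tau_i}W(\tau)$. By \eqref{match}, \eqref{expand} and interior estimates,
\[
\p_1\p_3h_i(0)=-\delta^4p\,\p_{\tau_i}W+O(\delta^5),\qquad\|\nabla^3h_i\|_{L^\infty(B_1)}\lesssim\delta^5 .
\]
Hence \eqref{force} yields
\[
\bigl(\Pi(h_i)\bigr)_{i=1}^n=\delta^4p^2\bigl(\nabla W(\tau)+\mathcal E_\delta(\tau)\bigr),
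\]
where $\mathcal E_\delta$ is continuous and uniformly $O(\delta)$. By Lemma~\ref{convex}, $\nabla W$ is a diffeomorphism near $\tau^*$. Brouwer's theorem, applied to $\tau\mapsto(\nabla W)^{-1}(-\mathcal E_\delta(\tau))$, gives $\tau=\tau^*+O(\delta)$ at which every $\lambda_i$ vanishes.

The field $u$ of Section~\ref{s31} now satisfies the hypotheses of Lemma~\ref{reform}, and $v=u+e_1\in L^2\cap L^\infty$. Its curl is the measure $N\times(u_+-u_-)\,dS$ on the tori. The density vanishes nowhere, because $u_\pm$ are tangent and not parallel. This proves (i). Part (ii) follows from $\|h_j\|_{\mathcal H}\lesssim\delta^3$ and Lemma~\ref{convex}. Part (iii) follows from \eqref{expand} and \eqref{Gtop} after restoring $c$.
\end{proof}

\subsection{The obstruction in infinite depth}\label{s52}
From now on the depth is infinite, and we translate so that $S=\{x_3=\eta(x')\}$. The argument uses a Rellich identity, as in \cite{EWZ,LN}. Compactly supported vorticity does not contribute to it in three dimensions.

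\begin{proof}[Proof of Theorem~\ref{deep}(a)]
Choose a compact set $\mathcal C\subset\Omega$, with $\Omega\setminus\mathcal C$ connected, outside which the flow is $C^1$ and irrotational. Then $P+gx_3+\frac12|u|^2$ is constant on $\Omega\setminus\mathcal C$. Let $\zeta\in C_c^\infty(\Omega)$ equal $1$ near $\mathcal C$. Testing the momentum equation with $\zeta e_3$ gives
\[
0=\int T(u)e_3\cdot\nabla\zeta=\int T(v)e_3\cdot\nabla\zeta+c\int(v_3\p_1\zeta-v_1\p_3\zeta).
\]
The last integral equals $\langle\curl v,\zeta e_2\rangle=\langle\curl v,\nabla(x_2\zeta)\rangle=0$.

Apply the divergence theorem to $(1-\zeta)\chi(|x|/R)T(v)e_3$. Since $v\in L^2(\Omega)$ and $v\cdot(-\nabla\eta,1)=-c\p_1\eta$ on $S$, we obtain
\[
\int_{\R^2}\chi(|x|/R)\Bigl(\tfrac12|v|^2+cv_3\p_1\eta\Bigr)\Big|_S\,dx'\longrightarrow0\qquad\text{as }R\to\infty .
\]
By Young's inequality and Fatou's lemma, $v|_S\in L^2(\R^2)$. Hence
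\begin{equation}\label{rellich}
\int_{\R^2}\Bigl(\tfrac12|v|^2+cv_3\p_1\eta\Bigr)\Big|_S\,dx'=0 .
\end{equation}
With norms in $L^2(\R^2)$, this says that $\|v+c\,\p_1\eta\,e_3\|=c\|\p_1\eta\|$. In particular $\|v_1\|\le c\|\nabla\eta\|$ and $\|v\|\le2c\|\nabla\eta\|$.

On $S$ the function $g\eta+\sigma\mathcal K-cv_1+\frac12|v|^2$ is constant. It lies in $L^1+L^2$, so it vanishes. Multiplying it by $\eta$ and integrating gives
\[
g\|\eta\|^2+\frac{\sigma\|\nabla\eta\|^2}{\sqrt{1+\|\nabla\eta\|_\infty^2}}\le c^2\|\eta\|\|\nabla\eta\|+2c^2\|\eta\|_\infty\|\nabla\eta\|^2 .
\]
The first term on the right is at most $g\|\eta\|^2+\frac{c^4}{4g}\|\nabla\eta\|^2$, and \eqref{lower} follows.
\end{proof}

\subsection{Existence in infinite depth}
We again take $c=1$, and choose the unit of length so that $g=\sigma=\frac12(1+\eps^2)$. Then $c_*^2/c^2=1+\eps^2$. The background will be the irrotational wave of elevation discovered by Buffoni, Groves and Wahl\'en \cite{BGW22}. We need to know that it is nondegenerate, so we repeat their reduction in spaces suited to this purpose.

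Let $\mathcal A^s$ be the space with norm
\[
\|f\|_s=\|\langle k\rangle^s\hat f\|_{L^1(\R^2)}+\eps\|\langle k\rangle^s\hat f\|_{L^2(\R^2)} .
\]
For functions on $\R^2\times\{z<0\}$, read $|\hat f(k)|$ as the norm in $L^2(dz)$. By Young's inequality, $\|f_1f_2\|_s\lesssim\|f_1\|_s\|f_2\|_s$ for $s\geq 0$, uniformly in $\eps$, when one factor is independent of $z$.

In the coordinates $(x',z)$ with $z=x_3-\eta(x')$, the first two equations of \eqref{outer} become
\begin{equation}\label{flat}
\nabla\Phi=\nabla\Phi_\eta+\mathbb P\bigl((I-M)\nabla\Phi+\f\bigr),\qquad\hat\Phi_\eta=-\frac{ik_1}{|k|}e^{|k|z}\hat\eta .
\end{equation}
Here $I-M$ is a polynomial in $\nabla\eta$ without constant term, $\mathbb P$ is the $L^2$ projection onto gradients, and, with $f_0$ as in \eqref{f0},
\begin{equation}\label{ff}
\f=f_0(x',z+\eta)\,(1,0,-\p_1\eta).
\end{equation}
The operator $\mathbb P$ acts at each frequency $k$ as an orthogonal projection in $L^2(dz)$, so it has norm at most one on $\mathcal A^s$. A Neumann series therefore solves \eqref{flat}, and $\nabla\Phi\in\mathcal A^{7/2}$ is analytic in $(\eta,\f)$ on a ball of $\mathcal A^5\times\mathcal A^{7/2}$ whose radius is independent of $\eps$.

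The trace $\Phi_S=\Phi|_{z=0}$ satisfies $|k||\hat\Phi_S|^2\le\int|\widehat{\nabla\Phi}|^2dz$, so $\nabla\Phi_S\in\mathcal A^3$. The surface velocity is
\[
v_3=\frac{\nabla\Phi_S\cdot\nabla\eta-\p_1\eta}{1+|\nabla\eta|^2},\qquad(v_1,v_2)=\nabla\Phi_S-v_3\nabla\eta .
\]
The outer problem thus reduces to the analytic equation
\[
\mathcal B(\eta,\f):=g(\eta+\mathcal K)-v_1+\tfrac12|v|^2=0\quad\text{in }\mathcal A^3 .
\]

\begin{lemma}\label{lump}
For small $\eps$ there is an even solution $\eta^\eps$ of $\mathcal B(\eta,0)=0$ at which $D_\eta\mathcal B$ is invertible on even functions. Its velocity satisfies $\|v^\eps\|_\infty\lesssim\eps$, and $v_1^\eps>0$ at the crest $\eta^\eps(0)e_3$.
\end{lemma}

\begin{proof}
Write $\mathcal B(\eta,0)=m_\eps(D)\eta+\mathcal N_2(\eta,\eta)+\mathcal N_3(\eta,\eta,\eta)+\cdots$ with symmetric multilinear forms, where
\[
m_\eps(k)=\tfrac12(|k|-1)^2+\frac{k_2^2}{|k|}+\tfrac12\eps^2(1+|k|^2).
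\]
The symbols of $\mathcal N_2$ and $\mathcal N_3$ are locally Lipschitz. To see this, use the expansion $|D|+\mathcal G_1+\mathcal G_2+\cdots$ of the Dirichlet--Neumann operator \cite{CS}, in which
\[
\mathcal G_1=-\dv\eta\nabla-|D|\eta|D|,\qquad\mathcal G_2=|D|\eta|D|\eta|D|-\tfrac12|D|^2\eta^2|D|-\tfrac12|D|\eta^2|D|^2 .
\]
Both operators begin and end with a first order factor. Hence in the expansion of $\nabla\Phi_S=-\nabla(|D|+\mathcal G_1+\mathcal G_2+\cdots)^{-1}\p_1\eta$, every $|D|^{-1}$ stands between two such factors, and the resulting multipliers are Lipschitz.

Split $\eta=\eta_1+\eta_2$, where $\hat\eta_1$ is supported in the discs $|k\mp e_1|<\frac14$ and $\hat\eta_2$ outside them. Outside the discs $m_\eps\gtrsim\langle k\rangle^2$, and the spectrum of $\mathcal N_2(\eta_1,\eta_1)$ misses them. The implicit function theorem gives
\[
\eta_2=-m_\eps(D)^{-1}\mathcal N_2(\eta_1,\eta_1)+O(\|\eta_1\|_0^3).
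\]
The remaining equation, on the discs, is
\begin{equation}\label{red}
m_\eps(D)\eta_1+\mathcal N_3(\eta_1,\eta_1,\eta_1)-2\mathcal N_2\bigl(\eta_1,m_\eps(D)^{-1}\mathcal N_2(\eta_1,\eta_1)\bigr)+O(\|\eta_1\|_0^4)=0 .
\end{equation}
The remainders are analytic, uniformly in $\eps$.

The symbol of the cubic term is Lipschitz in $\eps$ and the three frequencies. Only two frequencies near $e_1$ and one near $-e_1$ produce a frequency near $e_1$. The value of the symbol at $\eps=0$ and $(e_1,e_1,-e_1)$ can be read off from the Stokes expansion
\[
\eta=t\cos x_1-t^2\cos2x_1,\qquad\Phi=\bigl(t+\tfrac{13}8t^3\bigr)e^{x_3}\sin x_1-\tfrac32t^2e^{2x_3}\sin2x_1 .
\]
This solves both boundary conditions to order $t^2$, and the first harmonic of the kinematic condition to order $t^3$. The coefficient of $t^3\cos x_1$ in $\frac12(\eta+\mathcal K)-v_1+\frac12|v|^2$ is $-\frac3{16}+\frac32-2=-\frac{11}{16}$, in agreement with \cite{BGW22}.

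Put $\eta_1=\eps\operatorname{Re}(\zeta(\eps x')e^{ix_1})$, where $\hat\zeta$ is real and even in $k_2$. Let $|\zeta|_s=\|\langle k\rangle^s\hat\zeta\|_{L^1\cap L^2}$, so that $\|\eta_1\|_0$ is comparable to $\eps|\zeta|_0$. Then \eqref{red} is equivalent to
\begin{equation}\label{nls}
\zeta=R_\eps(D)\Bigl(\tfrac{11}{16}|\zeta|^2\zeta+r_\eps(\zeta)\Bigr),\qquad R_\eps(k)=\frac{\eps^2\,1_{\{\eps|k|<1/4\}}}{m_\eps(e_1+\eps k)} .
\end{equation}
We define the bracket for all $\zeta$ by first truncating $\hat\zeta$ to $\eps|k|<\frac14$. This truncation changes $\zeta$ by $O(\eps|\zeta|_1)$ in $|\cdot|_0$. Together with the Lipschitz bound, this shows that $r_\eps$ and its derivative are $O(\eps)$ from bounded sets in $|\cdot|_1$ to $|\cdot|_0$. Taylor expansion of $m_\eps$ gives
\[
\langle k\rangle|R_\eps-R_0|\lesssim\eps,\qquad R_0=\bigl(1+\tfrac12k_1^2+k_2^2\bigr)^{-1}.
\]
Thus \eqref{nls} is an $O(\eps)$ perturbation, in $C^1$ for the norm $|\cdot|_1$, of the fixed point form of
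\[
-\tfrac12\p_1^2\zeta-\p_2^2\zeta+\zeta=\tfrac{11}{16}|\zeta|^2\zeta .
\]
This equation has a positive even Schwartz solution $\zeta_0$, and the kernel of its linearization is spanned by $\p_1\zeta_0$, $\p_2\zeta_0$ and $i\zeta_0$ \cite{K,We}. No nonzero real combination of these has a real Fourier transform. The linearization of the fixed point form is the identity plus a compact operator, so it is invertible in our class.

We obtain a nondegenerate solution $\zeta_0+O(\eps)$ of \eqref{nls}. Eliminating $\eta_2$ preserves invertibility of the derivative, so $D_\eta\mathcal B$ is invertible. Since $v^\eps\in L^2$ and $\eta^\eps$ has five bounded derivatives, local Schauder estimates show that $v^\eps$ is $C^2$ up to $S$ and tends to zero at infinity. The maximum principle then gives $\|v^\eps\|_\infty\lesssim\|\eta^\eps\|_5\lesssim\eps$. At the crest, $v_1^\eps=\p_1\Phi_S(0)=\eps\zeta_0(0)+O(\eps^2)>0$.
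\end{proof}

The next lemma locates a position of zero force. Its proof recovers, on the vertical axis, the dipole far field found by Wheeler \cite{Wh}, without assuming a rate of decay.

\begin{lemma}\label{sign}
There are $z_-<z_+<\eta^\eps(0)$ such that $\p_3v_1^\eps(z_-e_3)<0<\p_3v_1^\eps(z_+e_3)$.
\end{lemma}

\begin{proof}
Fix $\eps$ and omit it from the notation. Below the surface, the physical potential has transform $Z(k)e^{|k|x_3}$. Apply Green's formula to the potential and to superpositions of $e^{-ik\cdot x'\pm|k|x_3}$ with amplitudes in $C_c^\infty(\R^2\setminus\{0\})$, as in \cite{AFM}. For almost every $k$ we find
\[
\int_{\R^2}e^{-ik\cdot x'\pm|k|\eta}\Bigl(-\p_1\eta\pm\frac{ik}{|k|}\cdot\nabla\Phi_S\Bigr)dx'=\begin{cases}0&\text{for }+,\\2|k|Z(k)&\text{for }-.\end{cases}
\]
Here we expand $e^{\pm|k|\eta}$; the first term is an $L^2$ Fourier transform and the other integrals converge absolutely. For $|k|\le1$, the first identity and the sum of the two give
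\begin{equation}\label{low}
|\widehat{\p_1\Phi_S}|\lesssim|k|(1+|\hat\eta|),\qquad|k|Z=-ik_1\hat\eta+ik\cdot\widehat{\eta\nabla\Phi_S}+O(|k|^2).
\end{equation}
Bernoulli's equation reads $g(\eta+\mathcal K)=\p_1\Phi_S-(\frac12|v|^2+v_3\p_1\eta)$. The last bracket is integrable, and its integral vanishes by \eqref{rellich}. Also $\hat{\mathcal K}=|k|^2\hat\eta+O(|k|)$. With the first part of \eqref{low}, this shows that $\hat\eta(k)\to0$ as $k\to0$.

By parity $\int\eta\,\p_2\Phi_S=0$, and by the kinematic condition $\int\eta\,\p_1\Phi_S=\|v\|_{L^2(\Omega)}^2>0$. The second part of \eqref{low} now gives $ik_1Z=-\|v\|^2_{L^2(\Omega)}k_1^2/|k|+o(|k|)$. Therefore
\[
v_1(ze_3)=\frac1{4\pi^2}\int ik_1Z\,e^{|k|z}dk=-\frac{\|v\|_{L^2(\Omega)}^2+o(1)}{2\pi|z|^3}\qquad\text{as }z\to-\infty .
\]
So on the vertical axis $v_1$ tends to zero through negative values at great depth, and it is positive at the crest. The mean value theorem gives $z_\pm$.
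\end{proof}

\begin{proof}[Proof of Theorem~\ref{deep}(b)]
Fix any $\eps>0$ so small that Lemma~\ref{lump} holds and $\|v^\eps\|_\infty\le r_0/4$. Constants may now depend on $\eps$. Let $X_1=\tau e_3$ with $\tau\in[z_-,z_+]$, and choose $d$ so that the balls $\overline{B_{3d}(X_1)}$ lie below the surface $x_3=\eta^\eps$. We solve \eqref{inner}--\eqref{match} with $n=1$.

For $f_0\in C^7$ supported in a fixed compact set, \eqref{ff} defines a $C^1$ map $(\eta,f_0)\mapsto\f\in\mathcal A^{7/2}$. Indeed, composition is $C^1$ with values in $H^5(\R^2;L^2(dz))$, and $\mathcal A^5\subset H^5\subset\mathcal A^{7/2}$. By Lemma~\ref{lump}, the outer problem has a solution near the irrotational wave, with $\eta$ and the flattened $\nabla\Phi$ Lipschitz in $f_0$. On returning to physical coordinates, a change in $\eta$ alters $\Phi$ in $L^2(B_d(X_1))$ by at most its supremum times $\|\p_z\Phi\|_{L^2}$. Hence the odd harmonic function $\Phi|_{B_d(X_1)}$ is Lipschitz in $f_0$ in $L^2$, and so in $C^3(B_{d/2}(X_1))$.

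As in Proposition~\ref{glue}, the map $h\mapsto f_0$ has size and Lipschitz constant $O(\delta^3)$. The right side of \eqref{match} has norm at most $2\|v^\eps\|_\infty+O(\delta^3)\le r_0$. It therefore defines a contraction of the ball $\|h\|_{\mathcal H}\le r_0$, whose fixed point is continuous in $\tau$. By \eqref{force},
\[
\Pi(h)=-\delta\,p(h)\,\p_3v_1^\eps(\tau e_3)+O(\delta^2),\qquad p(h)\le p/2<0 .
\]
For small $\delta$ this has opposite signs at $\tau=z_\pm$, by Lemma~\ref{sign}. Hence $\lambda=0$ for some $\tau$, and Lemma~\ref{reform} gives the required wave. Its profile is $\eta^\eps+O(\delta^3)$, which is not flat.
\end{proof}

\end{document}
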